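\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cir}{\Gamma_0}
\newcommand{\mfl}{{\rm MFL}}
\newcommand{\mlr}{{\rm MLR}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}

\begin{document}
\title{Phase separation in random cluster models:\\ the limit law of maximum local deviation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Condition a subcritical planar random cluster model on the event that the outermost open circuit around the origin encloses area at least $n^2$. Hammond proved that the maximum local roughness and the maximum facet length of this circuit have orders $n^{1/3}(\log n)^{2/3}$ and $n^{2/3}(\log n)^{1/3}$. He conjectured that the normalized quantities converge to constants, and asked for the scale and law of their fluctuations.

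We prove the conjecture for every $q\ge1$ throughout the subcritical phase. The constants are explicit functions of the area and the extreme curvatures of the Wulff shape. The fluctuations are Gumbel, on the scales $n^{1/3}(\log n)^{-1/3}$ and $n^{2/3}(\log n)^{-2/3}$. We also find the exact exponential rate of both upper tails for all deviations of size $o(n)$.
\end{abstract}

\subsection*{Glossary of notation}
\begin{center}
\begin{tabular}{lll}
$P_n$, $Z_n$ & the conditioned law, the probability of the conditioning & \S1\\
$K$, $\chi$, $\rho$ & the Wulff shape, its radius of curvature, its dilation factor & \S1\\
$X(\gamma)$, $\A(\gamma)$ & displacement and signed area of a curve & \S2.1\\
$a_r$, $F_r$, $\Delta_r$ & area, free energy and free energy gain of a Wulff arc & \S2.1\\
$w$, $\pi_t$ & the weight and the tilted law of a block & \S2.4\\
$z_j$, $\G$ & the corners, the event that they are well placed & \S4\\
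$H_F$, $H_R$ & longest facet and greatest depth under a concave majorant & \S6
\end{tabular}
\end{center}

\section{Introduction}
When two phases coexist in the plane and one of them is made to occupy a large area $n^2$, it collects into a single droplet. From far away, the droplet is a smooth convex body, the Wulff shape. From nearby, its boundary looks like a random walk. The two descriptions meet at length $n^{2/3}$, where the fluctuation of the walk and the bending of the Wulff curve both have order $n^{1/3}$. One therefore pictures the convex hull of the droplet as a polygon with about $n^{1/3}$ sides, beneath each of which the boundary makes an inward excursion. This article finds the law of the longest side and of the deepest excursion.

\begin{definition}
Fix $q\ge1$ and $0<\beta<\beta_c=\frac12\log(1+\sqrt q)$, and put $p=1-e^{-2\beta}$. Let $P$ be the random cluster measure on $\Z^2$: the unique infinite-volume limit of the measures with weights $p^{\#\rm open}(1-p)^{\#\rm closed}q^{\#\rm clusters}$. Let $\cir$ be the outermost open circuit enclosing the origin, ${\rm INT}(\cir)$ the region it encloses, and $\C$ its open cluster. Set
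$$Z_n=P\big(|{\rm INT}(\cir)|\ge n^2\big),\qquad P_n=P\big(\,\cdot\,\big|\,|{\rm INT}(\cir)|\ge n^2\big).$$
\end{definition}
\begin{definition}
A facet is a side of the polygon $\partial{\rm conv}(\cir)$. The maximum facet length $\mfl$ is the length of the longest facet. The maximum local roughness $\mlr$ is the greatest distance from a vertex of $\cir$ to $\partial{\rm conv}(\cir)$.
\end{definition}

Alexander \cite{alex} bounded an averaged local roughness by $O(n^{1/3}(\log n)^{2/3})$, and Uzun and Alexander \cite{uzun} gave a lower bound on $\mlr$ for percolation. Hammond \cite{h1,h2,h3} showed that $\mlr$ and $\mfl$ lie within constant factors of $n^{1/3}(\log n)^{2/3}$ and $n^{2/3}(\log n)^{1/3}$. The main theorems of \cite{h1} state that, for large $t$,
\begin{align*}
P_n\big(\mlr\ge tn^{1/3}(\log n)^{2/3}\big)&\le e^{-ct^{6/5}\log n}&&\text{if }t=O(n^{5/36}(\log n)^{-C}),\\
P_n\big(\mfl\ge tn^{2/3}(\log n)^{1/3}\big)&\le e^{-ct^{3/2}\log n}&&\text{if }t=o(n^{1/3}(\log n)^{-5/6}).
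\end{align*}
Conjecture 1 of \cite{h1} asserts that both normalized maxima concentrate at constants, and the paragraph after it asks for their fluctuations.

\begin{definition}
Let $\xi(x)=-\lim_k k^{-1}\log P(0\leftrightarrow\lfloor kx\rfloor)$. The Wulff shape is $K=\{t:\ip tx\le\xi(x)\ \forall x\}$. Its boundary is analytic and has positive curvature \cite[Theorem B]{civ}. Let $\chi(\theta)$ be the radius of curvature of $\partial K$ where the outward normal has argument $\theta$, and let $\chi_-$ and $\chi_+$ be the minimum and maximum of $\chi$. Put
$$\rho=\frac n{|K|^{1/2}},\qquad d_1=\Big(\frac{3}{128\,\chi_-|K|^{1/2}}\Big)^{1/3},\qquad d_2=2\Big(\frac{\chi_+}{|K|}\Big)^{1/3}.$$
\end{definition}

Our first two results give the exact tail rates for every deviation that is not macroscopic.
\begin{theorem}\label{thmR}
If $\liminf t_n>1$ and $t_n=o\big((n/\log n)^{2/3}\big)$, then
$$P_n\big(\mlr\ge t_nd_1n^{1/3}(\log n)^{2/3}\big)=\exp\big\{-\big(\tfrac13+o(1)\big)(t_n^{3/2}-1)\log n\big\}.$$
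\end{theorem}
\begin{theorem}\label{thmF}
If $\liminf t_n>1$ and $t_n=o\big((n/\log n)^{1/3}\big)$, then
$$P_n\big(\mfl\ge t_nd_2n^{2/3}(\log n)^{1/3}\big)=\exp\big\{-\big(\tfrac13+o(1)\big)(t_n^{3}-1)\log n\big\}.$$
\end{theorem}

The central result determines the probabilities themselves, up to a factor $1+o(1)$. Let $a_1<0$ be the largest zero of the Airy function, and set $\varpi=2^{1/3}|a_1|$. Define
\begin{align*}
\Lambda_R(y)&=8\sqrt{\pi/3}\,(4y/3)^{7/4}e^{-2(4y/3)^{3/2}},&\tau_R(\theta)&=\big(2\rho/\chi(\theta)\big)^{1/3},\\
\Lambda_F(y)&=8\sqrt{2\pi}\,y^{1/2}e^{-y^3/6-\varpi y},&\tau_F(\theta)&=\big(4\rho^2\chi(\theta)\big)^{1/3},
\end{align*}
and, for $\bullet\in\{R,F\}$,
$$\I_\bullet(x)=\int_0^{2\pi}\Lambda_\bullet\Big(\frac x{\tau_\bullet(\theta)}\Big)\frac{\rho\chi(\theta)}{\tau_F(\theta)}\,d\theta .$$
\begin{theorem}\label{thmlaw}
Uniformly for $h/n^{1/3}$ and $\ell/n^{2/3}$ in $[1,n^{1/500}]$,
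$$P_n(\mlr\ge h)\sim1-e^{-\I_R(h)},\qquad P_n(\mfl\ge\ell)\sim1-e^{-\I_F(\ell)}.$$
\end{theorem}
This settles Hammond's conjecture and answers his question.
\begin{cor}\label{cormain}
In $P_n$-probability,
$$\frac{\mlr}{n^{1/3}(\log n)^{2/3}}\to d_1,\qquad\frac{\mfl}{n^{2/3}(\log n)^{1/3}}\to d_2 .$$
Let $h_n$ and $\ell_n$ be the largest solutions of $\I_R(h_n)=1$ and $\I_F(\ell_n)=1$. For every $s\in\R$,
$$P_n\Big(\mlr\le h_n\Big(1+\frac{2s}{\log n}\Big)\Big)\to e^{-e^{-s}},\qquad
P_n\Big(\mfl\le\ell_n\Big(1+\frac{s}{\log n}\Big)\Big)\to e^{-e^{-s}}.$$
\end{cor}
Along the way we show that $\log Z_n=-2|K|^{1/2}n+O(\log^3n)$. We do not treat conditioning on an area exactly equal to $n^2$.

\subsection{Related work}
D'Alimonte and Panis \cite{dp} proved the analogue of Hammond's constant-factor bounds for an oriented walk with an area constraint, and found the order of a typical facet in that model. We know of no earlier identification of the constants or the limit law in either model. Groeneboom \cite{g89,g11} described the concave majorant of Brownian motion with parabolic drift, and the functions $\Lambda_\bullet$ are computed from his formulas. That process also underlies a Gumbel limit in monotone estimation \cite{dkl}.

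Our inputs on the lattice model are the Ornstein--Zernike theory of Campanino, Ioffe and Velenik \cite{civ} and Hammond's regularity theorem \cite{h3}. The random marking that makes cluster weights factorize is due to Ott and Velenik \cite{ov}, who adapted \cite{cff}; we include a short proof of the version needed. Slowly varying tilts were applied to area constraints by Dobrushin and Hryniv \cite{dh} and by Hryniv and Ioffe \cite{hi}. Resampling a part of the circuit is the guiding idea of \cite{h1,h2}.

\subsection{An overview of the procedure}
We cut the cluster into boundedly many arcs, and each arc into microscopic blocks whose weights multiply. We then compare an arc with a Markov chain of blocks whose drift follows the Wulff curve. The comparison loses only a factor $e^{O(\log^3n)}$. This is accurate enough for the far tails, and it fixes the local curvature and variance with polynomially small error.

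For the limit law we can afford no such loss. We take a window of $n^{0.68}$ consecutive blocks and reveal everything except their order. The order is then almost uniform, subject to a lower bound on the area. A uniformly shuffled walk is close to a Brownian bridge, and conditioning a bridge on its area only adds a parabola. This gives the conditional chance that the window contains a long or deep facet, and a Poisson approximation follows.

\subsection{An explanation of the constants}
The following is heuristic. Where its direction is $\theta$, the circuit resembles a Brownian motion of variance $1/\chi$ minus a parabola of curvature $1/(\rho\chi)$. Flattening the parabola over length $\ell$ costs $\ell^3/(24\rho^2\chi)$. Pushing a point to depth $h$ below the middle of a chord of length $2a$ costs $\frac\chi a\big(h+\frac{a^2}{2\rho\chi}\big)^2$, whose minimum over $a$ is $(128\chi h^3/27\rho)^{1/2}$. Optimizing over $\theta$ gives the rates
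\begin{equation}\label{rates}
\mathcal R_F(\ell)=\frac{\ell^3}{24\rho^2\chi_+}=\frac{(\ell/d_2)^3}{3n^2},\qquad
\mathcal R_R(h)=\Big(\frac{128\chi_-h^3}{27\rho}\Big)^{1/2}=\frac{(h/d_1)^{3/2}}{3n^{1/2}}.
\end{equation}
There are about $n^{1/3}$ facets, so the maxima occur where these rates equal $\frac13\log n$.

\subsection{The structure of the paper}
Section 2 collects the tools. Section 3 proves lower bounds by constructing circuits. Section 4 makes the comparison with the Markov chain, and Section 5 deduces upper bounds on the far tails. Section 6 contains the Brownian calculations. Section 7 analyses the shuffle and completes the proofs.

\section{Notation and tools}
\subsection{Notation and Wulff arcs}
Positive constants $c,C$ may change from line to line and do not depend on $n$, which is always large. We omit integer rounding. Let $J$ be the counterclockwise rotation by $\pi/2$, and put $\mathsf w=2|K|^{1/2}$.

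For a curve $\gamma$ from $x$ to $y$, put $X(\gamma)=y-x$ and $\xi(\gamma)=\int_\gamma\xi(dz)$. Let $\A(\gamma)$ be the signed area of the loop made of $\gamma$ and $[y,x]$. Circuits run counterclockwise. ``Above'' a chord means on its right, which is the outward side.

A point $t\in\partial K$ is \emph{dual} to $x$ if $\ip tx=\xi(x)$. Suppose that $t$ is dual to the direction $\theta$, and that $x$ has components $(s,y)$ along and across this direction, with $|y|\le s$. Then
\begin{equation}\label{stiff}
\xi(x)-\ip tx=\frac{\chi(\theta)y^2}{2s}\big(1+O(|y|/s)\big).
\end{equation}
Since $JK=K$, the vector $Jz/r$ is dual to the tangent of $r\partial K$ at $z$. Hence $\xi(r\partial K)=2r|K|$, and the radius of curvature of $r\partial K$ is $r\chi(\theta)$ where its tangent has direction $\theta$.

For $r\in[\rho/2,2\rho]$ and $|x|\le cn$, let $\mathsf c_r(x)$ be the short counterclockwise arc of a translate of $r\partial K$ that runs from $0$ to $x$. Put
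$$a_r(x)=\A(\mathsf c_r(x)),\qquad F_r(x)=\xi(\mathsf c_r(x))-\frac{a_r(x)}r,\qquad\Delta_r(x)=\frac{|x|^3}{24r^2\chi(\arg x)}.$$
Approximating the arc by a parabola and using (\ref{stiff}) gives
\begin{equation}\label{expand}
a_r(x)/r=2\Delta_r(x)\big(1+O(|x|/n)\big),\qquad F_r(x)=\xi(x)-\Delta_r(x)\big(1+O(|x|/n)\big).
\end{equation}
We use the Wulff inequality in its Bonnesen form \cite[Chapter 2]{dks}. If a simple closed curve $\gamma$ encloses area $n^2$, then $\xi(\gamma)\ge\mathsf wn$, and the Hausdorff distance satisfies
\begin{equation}\label{bonn}
\inf_zd_H(\gamma,z+\rho\partial K)\le C\big(\xi(\gamma)^2-(\mathsf wn)^2\big)^{1/2}.
\end{equation}

\subsection{Decorrelation of well-separated regions}
Whatever the configuration outside a ball of radius $R$, its centre is connected to its boundary with probability at most $Ce^{-cR}$; see \cite{bd} and \cite[\S1.1.3]{civ}. We call this \emph{exponential decay}.

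For a finite vertex set $V$, let $\psi(V)$ be the probability that all edges touching $V$ are closed, and put $\psi(A|B)=\psi(A\cup B)/\psi(B)$. The probability that a finite connected graph $G=(V,E)$ is an open cluster is
\begin{equation}\label{clus}
P[G]=\big(\tfrac p{1-p}\big)^{|E|}q^{1-|V|}\psi(V).
\end{equation}
\begin{lemma}\label{lemmix}
For all finite vertex sets $A,B,B'$,
$$1\le\frac{\psi(A|B\cup B')}{\psi(A|B)}\le\exp\Big\{C\sum_{a\in A}e^{-c\,d(a,B')}\Big\}.$$
\end{lemma}
\begin{proof}
Close the edges $e$ touching $A$ one at a time. Let $\mu$ be $P$ conditioned on the closure of the earlier edges and of those touching $B$. Let $\mu'$ be conditioned also on the closure of the edges touching $B'$. By FKG, $\mu'\le\mu\le P$ stochastically. Under $\mu$, given the union of the clusters meeting $B'$, the remaining configuration is dominated by $\mu'$. Thus
$$0\le\mu'(e\text{ closed})-\mu(e\text{ closed})\le P(e\leftrightarrow B')\le Ce^{-c\,d(e,B')}.$$
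Both closure probabilities are at least $1-p$. Take the product over $e$.
\end{proof}

\subsection{Radial regeneration structure}
Let $\bar z\in\Z^2$ minimize $d_H(\cir,\bar z+\rho\partial K)$. A vertex $v$ of $\cir$ is a \emph{regeneration site} if, for every other point $z\in\C$ whose angular distance from $v$ about $\bar z$ is at most $c_0$, the vector $z-v$ makes an angle at least $q_0$ with $\pm(v-\bar z)$. Here $c_0<q_0/2$ are small constants, and the tangents of $\partial K$ make angles at least $4q_0$ with the radii.
\begin{theorem}[Hammond]\label{thmham}
(i) For each $\delta>0$, $P_n\big(d_H(\cir,\bar z+\rho\partial K)>\delta n\big)\le e^{-c(\delta)n}$.

(ii) For $C\log n\le d\le cn$, with $P_n$-probability at least $1-e^{-cd}$, every sector of angle $d/n$ with apex $\bar z$ contains a regeneration site.
\end{theorem}
These are \cite[Proposition 1]{h1}, which rests on \cite{alex}, and \cite[Theorem 1.2]{h3}. Passing from centred to uncentred circuits costs a factor $Cn^2$ \cite[Section 2]{h1}, which the bounds absorb. On the two good events, $\C$ lies within $Cd$ of $\cir$.

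\subsection{Ornstein--Zernike results and blocks}
We recall what is needed from \cite[Theorem A and \S1.2]{civ}. First,
\begin{equation}\label{oz}
c|x|^{-1/2}e^{-\xi(x)}\le P(0\leftrightarrow x)\le e^{-\xi(x)}\qquad(x\ne0).
\end{equation}
Next, each $t_0\in\partial K$ has a cone $\mathcal Y=\{x:\ip{t_0}x\ge c\,\xi(x)\}$ and three families of finite connected graphs: the initial, interior and final \emph{pieces}. A piece has two roots, its start and its end, and $X$ denotes their difference. An initial piece lies in ${\rm end}-\mathcal Y$, a final piece lies in ${\rm start}+\mathcal Y$, and an interior piece lies in both.

A \emph{string} is any concatenation of pieces, all interior except that the first may be initial and the last final. It is determined by the rooted graph that it forms. It is \emph{complete} if pieces of all three kinds occur. Uniformly in $t_0$,
\begin{gather}
\sum_{\text{pieces }g}P[g]\,e^{\ip{t_0}{X(g)}+c|X(g)|}\le C,\label{gap1}\\
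P(0\leftrightarrow x,\text{ the cluster is not a complete string from $0$ to $x$})\le Ce^{-\ip{t_0}x-c|x|}.\label{gap2}
\end{gather}
(The weights of pieces in \cite{civ} differ from $P[g]$ by bounded factors, by finite energy and Lemma \ref{lemmix}.)

We now make the weights factorize, following \cite{ov}. Let a string have pieces $g_0,\dots,g_N$, with vertex sets $V_i$ and starts $x_i$. For $0\le k\le i$, put
$$\psi_i(k)=\psi\big(V_i\,\big|\,\{x_i\}\cup V_{i-k}\cup\dots\cup V_{i-1}\big),$$
and put $\psi_i(-1)=0$. By Lemma \ref{lemmix} and cone confinement, $\psi_i$ is nondecreasing and
\begin{equation}\label{memory}
\psi_i(k)/\psi_i(i)\ge\exp\{-Ce^{-ck}\}.
\end{equation}
Give the pieces independent \emph{marks} $k_i$ with ${\rm Prob}(k_i\le k)=\psi_i(k)/\psi_i(i)$. The weight of a marked string with graph $G$ is
$$w=\frac{P[G]\,{\rm Prob}(\text{marks})}{\psi(\{0\})}=\prod_i\big(\tfrac p{1-p}\big)^{|E(g_i)|}q^{1-|V_i|}\big(\psi_i(k_i)-\psi_i(k_i-1)\big).$$
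The $i$th factor depends only on $k_i$ and $g_{i-k_i},\dots,g_i$. For $i\ge1$, call $x_i$ a \emph{renewal} if $l-k_l\ge i$ for all $l\ge i$. Then $w$ factorizes at renewals.

\begin{definition}
A component is a marked string without renewals, or a rooted cluster $G$ that is not a complete string, with weight $P[G]/\psi(\{0\})$. A marked string of interior pieces without renewals is a block. A run is a concatenation of blocks. We write $D(g)$ for the diameter of a component.
\end{definition}
A marked cluster with two roots is thus a single component, or else a run with one further component at each end.
\begin{lemma}\label{lemblock}
Uniformly in $t_0$, we have $\sum_gw(g)e^{\ip{t_0}{X(g)}+cD(g)}\le C$, the sum being over components. There is $\epsilon_0>0$ such that, for $t\in\partial K$ with $|t-t_0|\le\epsilon_0$,
$$\pi_t(g)=w(g)e^{\ip t{X(g)}}$$
is a probability measure on blocks, with uniform exponential tails. If $t$ is dual to $\theta$, and $(T,Y)$ are the components of $X$ along and across $\theta$, then under $\pi_t$ we have $ET\ge c$, $EY=0$ and $EY^2=ET/\chi(\theta)$.
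\end{lemma}
\begin{proof}
Consider strings of $N$ pieces with displacement $x$, and multiply their weights by $e^{\ip{t_0}x}$. By (\ref{gap1}) and (\ref{memory}), the total is at most $C^Ne^{-c|x|}$. This is exponentially small when $N\le c'|x|$.

For larger $N$, the total is bounded by (\ref{oz}), and renewals are absent with probability at most $Ce^{-cN}$. Indeed, by (\ref{memory}) we may dominate the marks by i.i.d.\ variables with exponential tails and an atom at $0$. Renewals are the zeros of the chain $R_i=\max(k_i,R_{i+1}-1)$. For small $\lambda$ this chain satisfies $E(e^{\lambda R_i}|R_{i+1})\le e^{-\lambda}e^{\lambda R_{i+1}}+C$, so its hitting time of $0$ has exponential tails.

With (\ref{gap2}), this proves the first claim with $|X|$ in place of $D$. Components with $D\ge C|X|$ are handled by exponential decay.

The function $H(t)=\sum_{\rm blocks}we^{\ip tX}$ is therefore analytic near $t_0$. There, the series $\sum_xP(0\leftrightarrow x)e^{\ip tx}$ converges exactly when $\sum_NH(t)^N$ does. By (\ref{oz}), it converges inside $K$ and diverges outside. Hence $H=1$ on $\partial K$ near $t_0$. Differentiating this identity once and twice along $\partial K$ gives the two moment identities. Finally $ET\ge c$, because $\ip{t_0}X\ge c$ for every block.
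\end{proof}
The \emph{path} of a component or run is the self-avoiding path between its roots that has the greatest signed area. Areas and line integrals refer to this path. A run satisfies $|\A|\le CD^2$, since its path can be completed to a simple closed curve of diameter $O(D)$ around its two cones. The same holds for a component if a segment of length $2D$ leaves each root without meeting the component again. Sums involving line integrals are always restricted to components with $|\A|\le CD^2$.

\subsection{A tilt that follows the Wulff curve}
\begin{lemma}\label{lemfield}
There is $\epsilon_1>0$ with the following property. Let $r\in[\rho/2,2\rho]$ and $0<|x|\le\epsilon_1n$, with $x$ within angle $\epsilon_1$ of the direction dual to $t_0$. On the disc of radius $C\epsilon_1n$ about $0$, there is a $C/n$-Lipschitz field $t(\cdot)$ with values in $\partial K$, within $\epsilon_0$ of $t_0$, that is dual to the tangent along $\mathsf c_r(x)$. For curves $\gamma$ in the disc starting at $z$,
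\begin{equation}\label{stokes}
\int_\gamma t\le F_r(X(\gamma))+\A(\gamma)/r,\qquad\text{with equality if $\gamma$ runs from $0$ to $x$}.
\end{equation}
For components and runs,
\begin{equation}\label{freeze}
\int_\gamma t=\ip{t(z)}{X(\gamma)}+O(D(\gamma)^2/n).
\end{equation}
The sum of $w(\gamma)e^{\int_\gamma t}$ over the runs, or the marked clusters, that start at a given point and stay in the disc is at most $Cn$. In particular,
\begin{equation}\label{partition}
\sum_{\text{runs }\gamma:\,X(\gamma)=x}w(\gamma)e^{\A(\gamma)/r}\le Cn\,e^{-F_r(x)}.
\end{equation}
\end{lemma}
\begin{proof}
Take the first coordinate axis along $x$. Near $t_0$, the curve $\partial K$ is a graph $t_1=\varphi(t_2)$. If $\mathsf c_r(x)\subset z^*+r\partial K$, set $t_2(z)=(z_1-z_1^*)/r$ and $t_1=\varphi(t_2)$. On $\mathsf c_r(x)$ this field equals $J(z-z^*)/r$, so it is dual to the tangent.

The field has curl $1/r$. Apply Stokes' theorem to $\gamma$ and the Wulff arc with the same endpoints, and use $\ip t{dz}\le\xi(dz)$ on the arc. This gives (\ref{stokes}). Comparing $\gamma$ with its chord gives (\ref{freeze}).

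If $\epsilon_1$ is small, the error in (\ref{freeze}) is a small multiple of $D$. By Lemma \ref{lemblock}, the sum of $we^{\int t}$ is then at most $1+C/n$ over one block, and at most $C$ over one component. A run in the disc has at most $Cn$ blocks.
\end{proof}

\section{Building a circuit: the lower bounds}
\begin{prop}\label{proplow}
We have $Z_n\ge\exp\{-\mathsf wn-C\log^3n\}$. If $n^{2/3+1/500}\le\ell=o(n)$ and $n^{1/3+1/500}\le h=o(n)$, then
$$Z_nP_n(\mfl\ge\ell)\ge e^{-\mathsf wn-(1+o(1))\mathcal R_F(\ell)},\qquad Z_nP_n(\mlr\ge h)\ge e^{-\mathsf wn-(1+o(1))\mathcal R_R(h)}.$$
\end{prop}
Put $b=\log^3n$ and fix a small $\epsilon>0$. An \emph{open chain} is a polygonal line with lattice vertices in which consecutive vertices are joined by an open path of diameter at most $Cb$. The existence of an open chain with prescribed geometric properties is an increasing event.
\begin{lemma}\label{lemchain}
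(i) Let $cn\le|x^*|\le\epsilon n$ and $r\in[\rho/2,2\rho]$. There are $x=x^*+O(\sqrt n)$ and $a=a_r(x^*)+O(n^{3/2})$ such that the following has probability at least $e^{-F_r(x)-a/r-Cb}$. An open chain from $0$ to $x$ stays within $C\sqrt n$ of $\mathsf c_r(x^*)$, has signed area at least $a-Cbn$, and has all sides within angle $C\epsilon$ of $x^*$.

(ii) Let $x\in\Z^2$ with $\sqrt n\le|x|\le n$. With probability at least $n^{-1}e^{-\xi(x)}$, an open chain from $0$ to $x$ stays within $|x|^{1/2}\log n$ of $[0,x]$ and has all sides within angle $\epsilon$ of $x$.
\end{lemma}
\begin{proof}
(i) Take the field of Lemma \ref{lemfield} for $x^*$. Starting at $0$, append at each position $z$ a block with law $\pi_{t(z)}$. Stop when the coordinate along $x^*$ first exceeds $|x^*|$. The transverse distance to the Wulff arc is a martingale up to a drift $O(1/n)$ per step.

By the inequalities of Doob and Bernstein, all of the following hold with probability at least $1/2$:
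\begin{itemize}
\item the run stays within $C\sqrt n$ of the arc;
\item its blocks have diameter at most $\log^2n$;
\item any group of between $b$ and $2b$ consecutive blocks has diameter at most $Cb$ and direction within $C\epsilon$ of $x^*$.
\end{itemize}
Grouping the blocks then yields a chain whose area is within $Cbn$ of $\A$. The pair $(X,\A)$ takes polynomially many values, so some value $(x,a)$ retains probability $n^{-C}$. By (\ref{freeze}) applied to each block, and (\ref{stokes}), these runs have total $w$-weight at least $e^{-F_r(x)-a/r-C\log^2n}$. With probability at least a constant times this weight, one of them is the cluster of $0$.

(ii) Take $t_0$ dual to $x$ and multiply the weights by $e^{\xi(x)}$. The blocks become i.i.d., with centred transverse steps. By Lemma \ref{lemblock} and Bernstein's inequality, the clusters for which grouping fails to give such a chain have superpolynomially small weight. Now use (\ref{oz}).
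\end{proof}

\begin{proof}[Proof of Proposition \ref{proplow}]
We follow a Wulff curve, with one arc replaced by a \emph{defect} $\sigma$. This is a polygonal line with lattice vertices, whose chord has length $\ell$ and a fixed non-axial direction $\theta$. It has boundedly many sides, each of length at least $\sqrt n$ and within angle $O(\ell/n)$ of $\theta$. Put $k=\ell^3/n^2$. For the bound on $Z_n$ there is no defect, and $\ell=k=0$. With $C_1$ a large constant, set
$$d=\sqrt n+k,\qquad r=\rho-C_1d,\qquad S=\xi(\sigma)-\A(\sigma)/r-F_r(X(\sigma)).$$

\step{Closing the curve and adjusting its area.}
Choose boundedly many points $p_i$ in cyclic order on $r\partial K$, and put $x_i^*=p_{i+1}-p_i$. Each of the four points on the axes is listed twice. One $x_i^*$ equals $X(\sigma)$. The other nonzero ones have length between $cn$ and $\epsilon n$.

For an ordinary arc, take $(x_i,a_i)$ from Lemma \ref{lemchain}(i). For the defect, take $(x_i,a_i)=(X(\sigma),\A(\sigma))$. At a repeated point, take $a_i=0$, and let $x_i$ be an axial lattice vector in the tangent direction. These four \emph{connectors} can be given lengths in $[\sqrt n,C\sqrt n]$ so that $\sum x_i=0$.

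Let $A_0$ be the area of the polygon with sides $x_i$, and put $A=A_0+\sum a_i$. Then $A\le r^2|K|+Cnd<n^2$. Lengthening both horizontal connectors by one increases $A$ by an amount of order $n$. After $O(d)$ such steps,
$$A=n^2+C_2\big(bn+(d+\ell)^{3/2}\log n\big)+O(n),$$
where $C_2$ is a large constant.

Lay the parts end to end, starting next to $p_1$. Use Lemma \ref{lemchain}(ii) on the connectors and on the sides of $\sigma$. Let $\mathcal O$ be the event that all the chains exist. On $\mathcal O$ they form a closed polygon, which is a Lipschitz radial graph about $0$. If $C_2$ is large, its interior still has area at least $n^2$ after contraction by the factor $1-Cb/n$. The open paths wind around the contracted region without meeting it. Hence $\cir$ encloses that region, and $|{\rm INT}(\cir)|\ge n^2$.

\step{The cost of the construction.}
Put $f_i=\xi(x_i)$ for connectors and $f_i=F_r(x_i)$ otherwise. By FKG,
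$$-\log P(\mathcal O)\le\sum f_i-A_0/r+A/r+S+Cb.$$
Let $\bar t_i=J(p_i+p_{i+1})/2r$ and $F_r(0)=0$. We claim that
$$f_i=F_r(x_i^*)+\ip{\bar t_i}{x_i-x_i^*}+O(d^2/n).$$
For the connectors and the defect, this holds with no error. For an ordinary arc, (\ref{stokes}) shows that $F_r(x)\ge\int_{[0,x]}t$, with equality at $x_i^*$. The two gradients therefore agree there, and Stokes' theorem evaluates the second as $t(x_i^*)-Jx_i^*/2r=\bar t_i$. The Hessian of $F_r$ is $O(1/n)$ by scaling. This proves the claim.

Let $A_0^*$ be the area of the polygon with vertices $p_i$. Area is a quadratic form, and
$$A_0/r=A_0^*/r+\sum\ip{\bar t_i}{x_i-x_i^*}+O(d^2/n).$$
The linear terms cancel. Moreover $\sum F_r(x_i^*)-A_0^*/r=r|K|$, and $r|K|+n^2/r=\mathsf wn+O(d^2/n)$. We obtain
\begin{equation}\label{cost}
-\log P(\mathcal O)\le\mathsf wn+S+O\big(b+k^2/n+\sqrt k\log n\big).
\end{equation}
This proves the bound on $Z_n$. In the remaining cases the error term is $o(k)$.

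\step{The choice of defect.}
The event $\mathcal O$ depends only on the edges in a deterministic tube $\mathcal T$. Along the defect, except within $C\sqrt n$ of its ends, this tube has width $O(\sqrt\ell\log n)=o(\ell^2/n)$. Apply exponential decay in balls disjoint from $\mathcal T$. It shows that, given $\mathcal O$, the circuit $\cir$ lies within $\log^2n$ of $\mathcal T$ with probability $1-o(1)$.

Write $\chi=\chi(\theta)$ and $f_0(s)=s(\ell-s)/(2\rho\chi)$. If $\sigma$ is the graph of $f$ above its chord, then (\ref{stiff}) and (\ref{expand}) give
$$S=\frac\chi2\int_0^\ell(f'-f_0')^2+o(k).$$

For a long facet, take $f(s)=-\vartheta(\ell/n)\min(s,\ell-s)$ with $\vartheta$ small. Then $S=(1+O(\vartheta))\ell^3/(24\rho^2\chi)$. The hull contains points within $Cb$ of both ends of the defect. It therefore has no extreme point along the defect, except within $o(\ell)$ of those ends. Thus $\mfl\ge(1-o(1))\ell$.

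For a deep excursion, take $\ell=2a$ with $a^2=2\rho\chi h/3$. Let $f$ be a fine polygonal approximation of $f_0(s)-\frac{4h}{3a}\min(s,\ell-s)$, with $f(a)=-h$. Then $S$ is within a factor $1+O(\vartheta)$ of $16\chi h^2/9a=(128\chi h^3/27\rho)^{1/2}$. The circuit crosses the ray through the middle vertex of $\sigma$ within $o(h)$ of that vertex. Up to an error $Cb$, the hull contains the triangle spanned by $0$ and the chord. Thus $\mlr\ge(1-o(1))h$.

Finally, enlarge $\ell$ or $h$ by the factor $1+\vartheta$, let $\theta$ approach an extremal direction of $\chi$, and let $\vartheta\to0$.
\end{proof}

\section{From the droplet to runs of blocks}
Fix a small $c_1>0$, then a large integer $M$, then a small $\delta>0$. Let $\alpha$ be uniform on $[0,2\pi)$ and independent of the configuration. For $j\in\Z/M\Z$, let $\nu_j$ be the unit vector of argument $\alpha+2\pi j/M$, and let $v_j\in\partial K$ be the point with normal $\nu_j$.
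\begin{definition}\label{defcorner}
A vertex $v\in\C$ is a $j$-cut site if no other point $z\in\C$ with $|z-v|\le c_1n$ has $z-v$ within angle $q_0/2$ of $\pm v_j$. The corner $z_j$ is the $j$-cut site maximizing $\ip\cdot{\nu_j}$, with ties broken lexicographically. Let $\G$ be the event that the corners exist and that, for some $z^*$,
$$d_H(\C,z^*+\rho\partial K)\le\delta n\qquad\text{and}\qquad|z_j-z^*-\rho v_j|\le\delta n\ \text{ for all }j.$$
\end{definition}
Let $\mathcal H_d$ be the event that $d_H(\C,\bar z+\rho\partial K)\le d$ and every sector of angle $d/n$ contains a regeneration site. It does not depend on $\alpha$. Regeneration sites near the direction $v_j$ are $j$-cut sites. Hence, on $\mathcal H_d$ with $d\le cn$,
\begin{equation}\label{cand}
v\in\C,\ \ip v{\nu_j}\ge\ip{z_j}{\nu_j}\quad\Longrightarrow\quad|v-\bar z-\rho v_j|\le C\sqrt{dn}.
\end{equation}
Theorem \ref{thmham} now gives $P_n(\G^c)\le e^{-cn}$.

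\step{The law of the marked cluster.}
On $\G$, the cluster lies in a thin annulus. The segment through $z_j$ parallel to $v_j$ crosses the annulus and meets $\C$ only at $z_j$. These segments cut $\C$ into connected \emph{arcs} $\C_j$, running from $z_j$ to $z_{j+1}$. Decompose and mark each $\C_j$ independently as in Section 2.4, with $t_0=Jv_j$. The circuit $\cir$ is the concatenation of the paths of the components, and all of these satisfy $|\A|\le CD^2$.

Given $\C$, another cluster surrounds it with probability at most $e^{-cn}$. Fix $\alpha$, and consider marked clusters in $\G$, modulo translation, whose circuit encloses area at least $n^2$. By (\ref{clus}), each has $P_n$-probability
\begin{equation}\label{law}
(1+o(1))\,Z_n^{-1}\,\mathsf N\,\Xi\prod_jw(\C_j),\qquad\Xi=\frac{q\,\psi(\{0\})^M\,\psi(V(\C))}{\prod_j\psi(V(\C_j))}.
\end{equation}
Here $\mathsf N\asymp n^2$ is the number of lattice points inside the circuit. A point $a\in\C_j$ is at distance at least $c\,d(a,\{z_j,z_{j+1}\})$ from the other arcs. Lemma \ref{lemmix} thus gives $\Xi\le C$.

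\step{The comparison curve.}
Join consecutive corners by the Wulff arcs $z_j+\mathsf c_r(z_{j+1}-z_j)$. If the corners are exactly $z^*+\rho v_j$, the enclosed area is strictly decreasing in $r$ and equals $n^2$ at $r=\rho$. Since $\delta$ is small, we may therefore choose $r\in[\rho/2,2\rho]$, depending only on the corners, so that the resulting simple closed curve $\tilde\Gamma$ encloses area exactly $n^2$.

Let $t_j(\cdot)$ be the field of Lemma \ref{lemfield} for the $j$th arc of $\tilde\Gamma$. Put ${\rm EXC}=|{\rm INT}(\cir)|-n^2$. By (\ref{stokes}),
\begin{equation}\label{calib}
\sum_j\int_{\C_j}t_j=\mathsf wn+\mathcal E,\qquad\mathcal E=\big(\xi(\tilde\Gamma)-\mathsf wn\big)+{\rm EXC}/r.
\end{equation}
Both terms of $\mathcal E$ are nonnegative.

A \emph{section} is a run of consecutive blocks, or a single component, in one of the arcs.
\begin{prop}\label{propdom}
We have $Z_n\le n^Ce^{-\mathsf wn}$. Let $\Phi\ge0$ be a function of $\alpha$, the corners, an index $j$, a point $x$, and a section $\gamma$ of $\C_j$ starting at $x$. Then
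$$E_n\Big[1_\G\,e^{\mathcal E}\sum_{\rm sections}\Phi\Big]\le e^{C\log^3n}\sup\sum_\gamma\Phi\,w(\gamma)\,e^{\int_\gamma t_j},$$
where the supremum is over the arguments other than $\gamma$.
\end{prop}
\begin{proof}
By (\ref{calib}), the product of $e^{\mathcal E}$ and the probability (\ref{law}) is at most
$$Cn^2Z_n^{-1}e^{-\mathsf wn}\prod_jw(\C_j)e^{\int_{\C_j}t_j}.$$
There are polynomially many choices of the corners, of $j$ and of $x$. By Lemma \ref{lemfield}, each other arc, and each of the parts of $\C_j$ before and after $\gamma$, sums to at most $Cn$. The lower bound on $Z_n$ gives the second claim. Summing over all the arcs gives $Z_nP_n(\G)\le n^Ce^{-\mathsf wn}$, which is the first.
\end{proof}
\begin{lemma}\label{lemapriori}
Let $C\log^3n\le u=o(n)$. With $P_n$-probability at least $1-e^{-u}$, the event $\G$ occurs, every component has diameter at most $Cu$, ${\rm EXC}\le Cnu$, and
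$$|r-\rho|+\inf_zd_H(\tilde\Gamma,z+\rho\partial K)\le C\sqrt{nu}.$$
\end{lemma}
\begin{proof}
Taking $\Phi=1$ shows that $\mathcal E\le Cu$ with the required probability. Taking $\Phi$ to be the indicator of a component of diameter above $Cu$, and using Lemma \ref{lemblock} and (\ref{freeze}), bounds the diameters. The bound on $\tilde\Gamma$ follows from (\ref{bonn}). It implies that $a_r(x)-a_\rho(x)=O(n\sqrt{nu})$ for $x=z_2-z_1$. Since $|\partial_ra_r(x)|\ge cn$, the bound on $r$ follows.
\end{proof}

\section{The upper bounds on the far tails}
\begin{prop}\label{propfar}
If $n^{2/3+1/500}\le\ell=o(n)$ and $n^{1/3+1/500}\le h=o(n)$, then
$$-\log P_n(\mfl\ge\ell)\sim\mathcal R_F(\ell),\qquad-\log P_n(\mlr\ge h)\sim\mathcal R_R(h).$$
\end{prop}
\begin{proof}
The lower bounds on the probabilities follow from Proposition \ref{proplow} and the upper bound on $Z_n$. We prove the upper bounds. When treating $\mlr$, put $\ell=\sqrt{hn}$. Let $k=\ell^3/n^2$, and choose $u$ with $k\ll u\ll\ell^2/n$. Events of probability $O(e^{-u})$ are negligible.

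\step{Placing the facet in one arc.}
By Theorem \ref{thmham}, there is $d$ with $u\le d=o(n)$ and $P_n(\mathcal H_d^c)\le e^{-u}$. On $\mathcal H_d$, every facet has length $O(\sqrt{dn})$ and direction within $o(1)$ of the nearby Wulff tangent.

The circuit visits the extreme points of its hull in cyclic order. Select the longest facet or, for $\mlr$, the facet between whose ends the circuit visits its deepest vertex. This choice does not involve $\alpha$. So, given a cluster in $\mathcal H_d$, with probability $1-o(1)$ the facet is at distance at least $(dn^3)^{1/4}$ from every $\bar z+\rho v_j$.

At the cost of a factor $2$ we assume this, and we also assume the conclusions of Lemma \ref{lemapriori}. Then $r\sim\rho$. By (\ref{cand}), some run $\gamma$ in one arc has its ends within $Cu$ of the ends of the facet. Its displacement $X$ is $o(n)$, and is within angle $\epsilon_1/2$ of the direction dual to $t_0$, because $M$ is large. By Proposition \ref{propdom} and (\ref{stokes}), it suffices to bound, for each such $X$, the sum
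\begin{equation}\label{target}
\sum_\gamma w(\gamma)\exp\{F_r(X)+\A(\gamma)/r\}
\end{equation}
over the runs that can arise. The factor $e^{C\log^3n}$ and polynomial factors are $e^{o(k)}$.

\step{A long facet.}
Here $|X|\ge\ell-Cu$, and $\gamma$ rises at most $Cu$ above its chord. The polygon through its renewals is monotone in the direction $t_0$, and the diameters of its blocks sum to $O(|X|)$. Hence $\A(\gamma)\le Cu|X|$. By (\ref{oz}) and (\ref{expand}), the sum (\ref{target}) is at most
$$C\exp\{F_r(X)-\xi(X)+Cu|X|/n\}=e^{-(1+o(1))\Delta_\rho(X)}\le e^{-(1+o(1))\mathcal R_F(\ell)}.$$

\step{A deep excursion.}
By the case just proved, we may assume that $|X|\le C_3\ell$, with $C_3$ a large constant. Some renewal of $\gamma$ lies at distance $h'\ge h-Cu$ below the chord. It splits $\gamma$ into runs $\gamma_1,\gamma_2$ with displacements $X_1,X_2=O(\ell)$, which we fix. Then
$$\A(\gamma)=\A(\gamma_1)+\A(\gamma_2)-h'|X|/2.$$
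Let $t$ be dual to $X$, and put $s_i=\xi(X_i)-\ip t{X_i}\ge0$. Thus $\xi(X_1)+\xi(X_2)-\xi(X)=s_1+s_2$.

Fix a small $\vartheta>0$. If $X_i$ is within angle $\vartheta$ of $X$, bound the sum over $\gamma_i$ by (\ref{partition}). Otherwise bound it by $C\exp\{-\xi(X_i)+C|X_i|^2/n\}$, and note that $s_i\ge c_\vartheta|X_i|\ge c_\vartheta h'$. If this second case occurs for either $i$, then (\ref{target}) is at most $e^{-c_\vartheta h/2+O(k)}$. That is negligible, since $h/k\to\infty$.

In the remaining case, let $\ell_i>0$ be the component of $X_i$ along $X$, and put $\chi=\chi(\arg X)$. By (\ref{stiff}) and (\ref{expand}), minus the logarithm of (\ref{target}) is at least $(1-C\vartheta)\Theta-O(\vartheta k)$, where
\begin{align*}
\Theta&=\frac{\chi h^2}2\Big(\frac1{\ell_1}+\frac1{\ell_2}\Big)+\frac{h(\ell_1+\ell_2)}{2\rho}+\frac{(\ell_1+\ell_2)^3-\ell_1^3-\ell_2^3}{24\rho^2\chi}\\
&=\frac{\chi(\ell_1+\ell_2)}{2\ell_1\ell_2}\Big(h+\frac{\ell_1\ell_2}{2\rho\chi}\Big)^2 .
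\end{align*}
With $a=\sqrt{\ell_1\ell_2}$, we have $\Theta\ge\frac\chi a\big(h+\frac{a^2}{2\rho\chi}\big)^2\ge\mathcal R_R(h)$. Let $\vartheta\to0$.
\end{proof}

\section{The facets of Brownian motion with parabolic drift}
Let $S$ be a curve in a vertical strip. Write $H_F(S)$ for the greatest horizontal length of a segment of its least concave majorant. Write $H_R(S)$ for the greatest vertical distance of a point of $S$ below that majorant. For the graph of a function, both quantities are unchanged on adding an affine function. Neither decreases on adding a convex function, or on enlarging the interval.

Let $W$ be a two-sided standard Brownian motion, and put $f(s)=W(s)-s^2$.
\begin{prop}\label{propbm}
Let $\bullet\in\{F,R\}$. If $y\to\infty$, $T/y\to\infty$ and $T\Lambda_\bullet(y)\to0$, then
$$Q:={\rm Prob}\big(H_\bullet(f|_{[0,T]})\ge y\big)\sim T\Lambda_\bullet(y).$$
\end{prop}
\begin{proof}
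We first find the intensities of long and of deep facets for the majorant of $f$ on $\R$.

\step{Long facets.}
Let $V(a)$ be the location of the maximum of $W(s)-(s-a)^2$. The jumps of $V$ are the facets. We use the following results of Groeneboom \cite[Theorem 4.1 and Corollary 3.4]{g89}, restated in \cite[Section 2]{g11}. The process $V(a)-a$ is stationary, with density $\frac12\mathsf g(x)\mathsf g(-x)$. It jumps from $x$ to $x+\ell$ at rate $2\ell\,\mathsf p(\ell)\mathsf g(x+\ell)/\mathsf g(x)$. The function $\mathsf g$ is positive, bounded and integrable, and at $+\infty$
$$\mathsf g(x)\sim4xe^{-2x^3/3},\qquad\mathsf p(\ell)\sim2e^{-\varpi\ell}.$$
Also $\mathsf p(\ell)=(2\pi\ell^3)^{-1/2}E\exp\{-2\int e\}$, where $e$ is a Brownian excursion of length $\ell$.

It follows that facets of length in $d\ell$ have intensity $\ell\,\mathsf p(\ell)(\mathsf g*\mathsf g)(\ell)\,d\ell$ per unit length. Laplace's method gives
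\begin{equation}\label{conv}
\ell\,(\mathsf g*\mathsf g)(\ell)\sim2\sqrt{2\pi}\,\ell^{5/2}e^{-\ell^3/6}.
\end{equation}
Integrating, the intensity of facets longer than $y$ is asymptotic to $\Lambda_F(y)$.

\step{Deep facets.}
Given its concave majorant, a Brownian bridge makes independent Brownian excursions below it \cite{g83,bp}. On a bounded interval, and given its end values, $f$ is a bridge reweighted by $\exp\{2\int f\}$. Its excursions are thus independently reweighted by $\exp\{-2\int e\}$. The same is true on $\R$, since the majorants on growing intervals eventually agree on any compact set.

The intensity of facets of depth at least $y$ is therefore $\int\ell\,(\mathsf g*\mathsf g)(\ell)\,\mu(d\ell)$, where
$$\mu(d\ell)=(2\pi\ell^3)^{-1/2}E\big[e^{-2\int e};\max e\ge y\big]\,d\ell.$$
Let $u_0$ and $u_1$ solve $u''=(2\lambda+4x)u$, with $u_0(0)=0$, $u_0'(0)=1$ and $u_1(\infty)=0$. Split the excursion at its first visit to $y$, and apply the Feynman--Kac formula to both parts. This gives
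$$\hat\mu(\lambda):=\int e^{-\lambda\ell}\mu(d\ell)=\frac1{u_0(y)}\cdot\frac{u_1(y)}{u_1(0)}.$$
Put $k_0=\sqrt{2\lambda}$, $k_1=\sqrt{2\lambda+4y}$ and $\Sigma=(k_1^3-k_0^3)/6$. The standard Airy asymptotics give $u_0(y)\sim e^\Sigma/(2\sqrt{k_0k_1})$ and $u_1(y)/u_1(0)\sim\sqrt{k_0/k_1}\,e^{-\Sigma}$. Uniformly for $\lambda\asymp y\to\infty$, then,
\begin{equation}\label{laplace}
\hat\mu(\lambda)\sim2k_0\exp\{-(k_1^3-k_0^3)/3\}.
\end{equation}

Take $l=\sqrt{4y/3}$ and $\lambda=l^2/2$, so that $k_0=l$ and $k_1=2l$. Apply (\ref{laplace}) at $\lambda-s\sqrt l$ for fixed $s$. It shows that, under the probability measure $e^{-\lambda\ell}\mu(d\ell)/\hat\mu(\lambda)$, the variable $v=\sqrt l(\ell-l)$ converges in law to a centred Gaussian of variance $1/2$.

Next, $-\ell^3/6+\lambda\ell=l^3/3-(\ell-l)^2(\ell+2l)/6$. By (\ref{conv}), the ratio of $\ell(\mathsf g*\mathsf g)(\ell)e^{\lambda\ell}$ to $2\sqrt{2\pi}\,l^{5/2}e^{l^3/3}$ is bounded, and tends to $e^{-v^2/2}$ locally uniformly in $v$. The intensity is thus asymptotic to
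$$2l\,e^{-7l^3/3}\cdot2\sqrt{2\pi}\,l^{5/2}e^{l^3/3}\cdot\sqrt{2/3}=\Lambda_R(y).$$

\step{From intensities to probabilities.}
Call a facet \emph{large} if its length (for $F$) or its depth (for $R$) is at least $y$. Facets longer than $Cy$ have intensity $o(\Lambda_\bullet(y))$, even when weighted by their length. So the mean number of large facets meeting $[0,T]$, and the mean of the number $N$ contained in $[0,T]$, are both asymptotic to $T\Lambda_\bullet(y)$.

The first of these means bounds $Q$ from above. For the lower bound, note that $N\ge i$ gives $i$ non-overlapping intervals on each of which $H_\bullet\ge y$. Restart $f$ at the first time $s$ that $H_\bullet(f|_{[0,s]})\ge y$. The strong Markov property and affine invariance give ${\rm Prob}(N\ge i)\le Q^i$. Hence $EN\le Q/(1-Q)$.
\end{proof}

\section{The shuffling operation and the limit law}
We prove both parts of Theorem \ref{thmlaw} together. Write $x$ for $h$ or $\ell$, and drop the subscript from $H$, $\Lambda$, $\tau$ and $\I$. It suffices to treat sequences $x=x(n)$ along which $\I(x)$ is bounded. If $\I(x)\to\infty$, we may increase $x$ until $\I$ equals any given constant, and use monotonicity of the probability. In this section,
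$$m=n^{0.68},\qquad u=n^{0.01},\qquad\zeta=n^{-0.01}.$$

We have $x/\tau(\theta)\to\infty$ and $x/\tau(\theta)\le Cn^{0.002}$. So the integrand of $\I$ changes by a factor $1+o(1)$ when $\theta$ changes by $O(\zeta)$, or when $x$ changes by a factor $1+O(\zeta)$. We call this \emph{stability}. The integrand is also at least $e^{-Cn^{0.006}}$, so errors of size $n^Ce^{-cu}$ may be ignored.

\subsection{The regularity of runs}
\begin{lemma}\label{lemreg}
Outside an event of probability $e^{-cu}$, the following hold.
\begin{enumerate}
\item The conclusions of Lemma \ref{lemapriori} hold, $\mfl\le n^{0.67}$, and $\mathcal H_d$ occurs with $d=Cn^{0.9}$.
\item For each run of $m$ blocks in $\C_j$, starting at $z$, the averages of $X$ and $X\otimes X$ over its blocks are within $n^{-0.1}$ of their $\pi_{t_j(z)}$-means.
\item Each such run $\gamma$ satisfies $|\A(\gamma)/a_r(X(\gamma))-1|\le\zeta$.
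\end{enumerate}
\end{lemma}
\begin{proof}
We may assume the conclusions of Lemma \ref{lemapriori}. Proposition \ref{propfar} bounds $\mfl$.

For (2), apply Proposition \ref{propdom}. By (\ref{freeze}), replacing $we^{\int t_j}$ by the product measure $\pi_{t_j(z)}^{\otimes m}$ costs a factor $e^{C(mu)^2/n}=e^{Cn^{0.38}}$. Hoeffding's inequality, for variables truncated at diameter $Cu$, bounds the chance of a deviation by $\exp\{-cmn^{-0.2}u^{-4}\}=e^{-cn^{0.44}}$.

By (2), the chord of each run has length of order $m$, and direction within $Cn^{-0.1}$ of the corresponding tangent of $\tilde\Gamma$. Summing over successive runs shows that $\C$ is within $Cn^{0.9}$ of $\tilde\Gamma$. With Theorem \ref{thmham}(ii), this completes (1).

For (3), fix $X=X(\gamma)$ and a sign. Define $r'$ by $1/r'=(1\pm\zeta)/r$. Consider the runs with $\pm(\A/a_r(X)-1)>\zeta$. By (\ref{partition}) for $r'$, and (\ref{expand}), their contribution to (\ref{target}) is at most
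$$Cn\exp\big\{F_r(X)-F_{r'}(X)\mp\zeta(1\pm\zeta)a_r(X)/r\big\}=Cn\exp\{-\zeta^2\Delta_r(X)+o(1)\}.$$
Since $\zeta^2\Delta_r(X)\asymp n^{0.02}$, Proposition \ref{propdom} gives the result.
\end{proof}
Let $\G^*$ be the event of Lemma \ref{lemreg}. On $\G^*$, both the hull boundary and $\tilde\Gamma$ are within $Cn^{0.9}$ of a Wulff curve. Hence the supporting lines of the hull near a run of $m$ blocks make angles $O(n^{-0.05})$ with the chord of the run. Likewise, consecutive arcs of $\tilde\Gamma$ meet at angles $O(n^{-0.05})$.

\subsection{The shuffling operation}
Let $\upsilon$ be uniform on $\{0,\dots,m-1\}$ and independent of everything else.
\begin{definition}
On $\G$, the window $I=(j,i)$ consists of the blocks of $\C_j$ with indices in $(\upsilon+im,\upsilon+(i+1)m]$. It exists only if at least $n^{0.98}$ blocks of $\C_j$ lie on each side of it. A shuffle of $I$ permutes its blocks and leaves the rest of the marked cluster in place.

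Fix $\alpha$ and $\upsilon$. Two outcomes in $\G$ are in the same $I$-class if their corners and decompositions agree up to a shuffle of $I$. A class is good if it meets $\G^*$.
\end{definition}
\begin{lemma}\label{lemshuffle}
A good class consists of all the orderings of the window for which the circuit encloses area at least $n^2$. Their $P_n$-probabilities agree up to a factor $1+o(1)$, uniformly.
\end{lemma}
\begin{proof}
Start from an outcome in $\G^*$. Every ordering lies in the intersection of the cones at the two ends of the window. This set has diameter $O(m)$. It is at distance at least $cn^{0.98}$ from the corners and from the other arcs.

By (\ref{cand}), the vertices that compete to be $z_j$ are within $Cn^{0.95}$ of $z_j$. The double cones attached to them in Definition \ref{defcorner} are transversal to the Wulff curve, so they miss every ordering of the window. A shuffle thus preserves the corners, and it preserves $\G$.

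In (\ref{law}), a shuffle leaves $\prod_jw(\C_j)$ unchanged. It changes $\mathsf N$ by $O(m^2)$. By Lemma \ref{lemmix}, with $A$ the window, $B$ the rest of its arc and $B'$ the other arcs, it changes $\Xi$ by a factor $1+o(1)$.
\end{proof}

Let the chord of the window have length $L$ and direction $\theta$. We use affine coordinates $(s,y)$ with origin at the start of the window. The coordinate $y$ is the signed distance above the chord. The coordinate $s$ is the multiple of $\ip{t_0}\cdot$ that measures length along the chord. These coordinates preserve unsigned area. The path $S_I$ of the window lies in the strip $0\le s\le L$, and the rest of its arc lies outside. Put
$$\iota_I=1\{H(S_I)\ge x\},\qquad\lambda_I=\frac L{\tau_F(\theta)}\Lambda\Big(\frac x{\tau(\theta)}\Big).$$
The number $\lambda_I$ is constant on classes. Since $m/n=o(\zeta)$, stability gives $\lambda_I=o(\I(x))$ on good classes.

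On $\G^*$, the sum of the $\lambda_I$ is a Riemann sum along $\tilde\Gamma$, whose length element is $r\chi(\theta)\,d\theta$. The directions omitted near the corners fill $M$ intervals of length $O(n^{-0.02})=o(\zeta)$. By stability,
\begin{equation}\label{riemann}
\sum_I\lambda_I=(1+o(1))\,\I(x)\qquad\text{on }\G^*.
\end{equation}

\subsection{A shuffled window is a Brownian bridge}
Fix a good class, and let $(T_i,Y_i)$ be the displacements of its blocks in these coordinates. They are $O(u)$, with $\sum T_i=L\asymp m$ and $\sum Y_i=0$. Put $\sigma^2=L^{-1}\sum Y_i^2$. The area constraint reads $\A(S_I)\ge a$, where $a$ is constant on the class. For the member of the class in $\G^*$, we have $a=\A(S_I)-{\rm EXC}$. Lemmas \ref{lemblock} and \ref{lemreg}, with (\ref{expand}), give
\begin{equation}\label{param}
\sigma^2=\frac{1+O(\zeta)}{\chi(\theta)},\qquad\kappa:=\frac{12a}{L^3}=\frac{1+O(\zeta)}{\rho\chi(\theta)}.
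\end{equation}
\begin{lemma}\label{lemcouple}
Order the blocks uniformly at random, with no constraint. There is a coupling with a Brownian bridge $B$ on $[0,L]$, of variance parameter $\sigma^2$, such that the following holds with probability at least $1-e^{-n^{0.05}/2}$. Every point of $S_I$ is within vertical distance $\eta=Cn^{0.23}$ of the graph of $B$, and $|\A(S_I)-\int B|\le C\eta L$.
\end{lemma}
\begin{proof}
Put $U=n^{0.05}$ and $v=m^{-1}\sum Y_i^2$. Let $(s_i,y_i)$ be the $i$th partial sum, and write $j=m-i$. Each estimate below fails with probability at most $n^Ce^{-U}$.

By Hoeffding's inequality for sampling without replacement, $|s_i-iL/m|\le Cu\sqrt{Um}$. By the same inequality, the $j$ unused values of $Y$ have empirical variance $v+O(u^2\sqrt{U/j})$.

The sequence $y_i/j$, for $i<m$, is a martingale. Its next increment is $O(u/j)$, with conditional variance equal to that empirical variance divided by $(j-1)^2$. Use Skorokhod's embedding to write $y_i/j=W(\mathsf t_i)$. The increments of $\mathsf t_i$ have these variances as conditional means, and have exponential tails on the scale $u^2/j^2$. Bernstein's inequality for martingales gives
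$$\big|\mathsf t_i-v(1/j-1/m)\big|\le Cu^2Uj^{-3/2}.$$
Over an interval of this radius about $v(1/j-1/m)$, the oscillation of $W$ is at most $CuUj^{-3/4}$.

For real $i\in[0,m)$, define $B(iL/m)=jW(v(1/j-1/m))$. This is the required bridge, and $|y_i-B(iL/m)|\le CuUm^{1/4}=Cn^{0.23}$. The oscillation of $B$ over distances $Cu\sqrt{Um}$ obeys the same bound. Blocks have diameter $O(u)$, so the first claim follows. For the second, the polygon through the $(s_i,y_i)$ is a graph, and its area differs from $\A(S_I)$ by $O(uL)$.
\end{proof}
\begin{lemma}\label{lemwindow}
Uniformly over good classes, $P_n(\iota_I=1\,|\,\text{the class})=(1+o(1))\lambda_I$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemshuffle}, we may use a uniform ordering conditioned on $\A(S_I)\ge a$. Put $\Pi(s)=s(L-s)/2$ and $\kappa_B=12L^{-3}\int B$, and write $B=B^\perp+\kappa_B\Pi$. Since ${\rm Cov}(B(s),\int B)=\sigma^2\Pi(s)$, the process $B^\perp$ is independent of $\kappa_B$. The variance of $\kappa_B$ is $12\sigma^2/L^3$, so $\kappa^2/{\rm Var}\,\kappa_B\asymp n^{0.04}$.

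\step{The area constraint.}
When the coupling succeeds, the event $\{\A(S_I)\ge a\}$ lies between the two events $\{\kappa_B\ge\kappa(1\pm Cn^{-0.13})\}$. By the Gaussian tail estimate, their probabilities are at least $e^{-Cn^{0.04}}$ and have ratio $1+O(n^{-0.09})$. Relative to these probabilities, the failure of the coupling and the event $\{\kappa_B>(1+\zeta)\kappa\}$ are both $O(e^{-u})$.

\step{The comparison of majorants.}
Suppose that the coupling succeeds and that $|\kappa_B/\kappa-1|\le\zeta$. We claim that $E_+\subseteq\{\iota_I=1\}\subseteq E_-$, where
$$E_\pm=\big\{H\big(B^\perp+(1\pm2\zeta)\kappa\Pi\big)\ge(1\pm\zeta)x\big\}.$$
For $H_R$, this follows from monotonicity and $|H_R(S_I)-H_R(B)|\le2\eta\le\zeta x$.

For $H_F$, suppose that the majorant of $S_I$ has a segment over $[s_1,s_2]$, with $s_2-s_1\ge x$. On this interval, $B$ exceeds its own chord by at most $2\eta$. Subtracting $\zeta\kappa\Pi$ lowers it relative to the chord by $\zeta\kappa(s-s_1)(s_2-s)/2$. At distance more than $\zeta x/2$ from both ends, this is at least $c\zeta^2n^{1/3}\gg\eta$. The majorant of $B-\zeta\kappa\Pi$ has no vertex there, and monotonicity gives $E_-$.

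Conversely, on $E_+$ the function $B+\zeta\kappa\Pi$ lies below its chord on an interval of length at least $(1+\zeta)x$. The same estimate shows that the majorant of $S_I$ has no vertex in this interval at distance more than $\zeta x/2$ from its ends. This proves the claim.

\step{Conclusion.}
The events $E_\pm$ are independent of $\kappa_B$. Up to an additive error $O(e^{-u})$, the conditional probability therefore lies between $(1-o(1)){\rm Prob}(E_+)$ and $(1+o(1)){\rm Prob}(E_-)$.

Without conditioning, $|\kappa_B|\le\zeta\kappa$ except with probability $e^{-cn^{0.02}}$. We may thus replace $B^\perp$ by $B$ in $E_\pm$, on changing $2\zeta$ to $3\zeta$. Up to an affine function, $B+\kappa'\Pi$ has the law of $\sigma W(s)-\kappa's^2/2$. This becomes $W(s)-s^2$ in horizontal units $(2\sigma/\kappa')^{2/3}$ and vertical units $\sigma(2\sigma/\kappa')^{1/3}$. By (\ref{param}), these units are $\tau_F(\theta)$ and $\tau_R(\theta)$, up to factors $1+O(\zeta)$.

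Proposition \ref{propbm} applies, since $L/\tau_F\asymp n^{1/75}\gg x/\tau$ and $\lambda_I\to0$. Stability completes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{thmlaw}}
Let $\NN=\NN(x)=\sum_I\iota_I$, with $\NN=0$ outside $\G$.

\step{The Poisson approximation.}
We use the identity behind Chen's method \cite{chen}:
$$(i+1)P_n(\NN=i+1)=\sum_IP_n(\iota_I=1,\ \NN-\iota_I=i).$$
The variable $\NN-\iota_I$ is constant on $I$-classes. Fix $i$. By Lemma \ref{lemwindow} and $\lambda_I\to0$, the right side equals
$$(1+o(1))E_n\Big[\sum_I\lambda_I(1-\iota_I);\ \NN=i,\ \G^*\Big]+o(\I)=\I\,P_n(\NN=i)+o(\I).$$
The last step uses (\ref{riemann}) and $\lambda_I=o(\I)$. Similarly, $E_n\NN=(1+o(1))\I$. Hence $\NN$ is tight, and the recursion gives $P_n(\NN=0)=e^{-\I}+o(1)$. If $\I\to0$, it also gives $P_n(\NN=1)\sim\I\sim E_n\NN$. In all cases,
\begin{equation}\label{poisson}
P_n(\NN(x)\ge1)\sim1-e^{-\I(x)}.
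\end{equation}

\step{From windows to the circuit.}
Let $\mathsf M$ denote $\mlr$ or $\mfl$. On $\G^*$, the hull boundary above a window is a concave graph with slopes $O(\zeta)$. It lies above the majorant of $S_I$, and its extreme points in the strip are vertices of that majorant. Hence $\NN(x)\ge1$ implies $\mathsf M\ge(1-C\zeta)x$.

For the converse, select a deepest vertex, or an end of a longest facet. This point depends only on the cluster. Given the cluster, with probability $1-o(1)$ over $\alpha$, the point is at distance at least $n^{0.99}$ from every $\bar z+\rho v_j$. Suppose that this holds and that $\G^*$ occurs. Then, with probability $1-o(1)$ over $\upsilon$, the point lies in a window, at least $Cn^{0.67}$ blocks from both of its ends.

Since $\mfl\le n^{0.67}$, the relevant facet then has both ends in this window. So it is a segment of the majorant of $S_I$, and $H(S_I)\ge(1-C\zeta)\mathsf M$. Up to errors $O(e^{-cu})$, we have shown that
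$$P_n\big(\NN((1+C\zeta)x)\ge1\big)\le P_n(\mathsf M\ge x)\le(1+o(1))P_n\big(\NN((1-C\zeta)x)\ge1\big).$$
Theorem \ref{thmlaw} follows from (\ref{poisson}) and stability.\qed

\subsection{The proofs of Theorems \ref{thmR} and \ref{thmF} and Corollary \ref{cormain}}
When $x/\tau_\bullet\to\infty$, the continuity of $\chi$ gives
$$\log\I_\bullet(x)=\tfrac13\log n-(1+o(1))\mathcal R_\bullet(x).$$
With (\ref{rates}) and Theorem \ref{thmlaw}, this proves the convergence to $d_1$ and $d_2$. It also proves Theorems \ref{thmR} and \ref{thmF} in the range of Theorem \ref{thmlaw}. Proposition \ref{propfar} covers the rest of the range.

Finally, let $x$ be within a factor $1+O(1/\log n)$ of $h_n$ or $\ell_n$. All but $o(1)$ of $\I_\bullet(x)$ comes from directions in which $-\log\Lambda_\bullet(x/\tau_\bullet)=(\frac13+o(1))\log n$. In these directions, multiplying $\ell_n$ by $1+s/\log n$, or $h_n$ by $1+2s/\log n$, multiplies the integrand by $e^{-s+o(1)}$. Thus $\I_\bullet\to e^{-s}$, and Theorem \ref{thmlaw} gives the Gumbel limits.\qed

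\end{document}
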